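# Finiteness of Brauer groups and the adelic Tate conjecture for divisors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety over a finitely generated field of characteristic $0$. We prove that the Galois-invariant part of the geometric Brauer group of $X$ is finite, which answers a question of Skorobogatov and Zarhin. More generally, only finitely many geometric Brauer classes have a Galois orbit of given size. It follows that the Tate conjecture for divisors holds in an integral and adelic form. The proof rests on a Liouville inequality for torsors under the Jacobian of a Lefschetz pencil.

## Introduction

Let $X$ be a smooth projective geometrically connected variety over a field $k$ that is finitely generated over $\mathbb Q$. Write $\overline X=X_{\bar k}$ and $\Gamma=\mathrm{Gal}(\bar k/k)$. For every $n$ there is an exact sequence of $\Gamma$-modules
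$$0\to \mathrm{NS}(\overline X)/n\to H^2(\overline X,\mu_n)\to \mathrm{Br}(\overline X)[n]\to 0 .\tag{0.1}$$
Thus $\mathrm{Br}(\overline X)^\Gamma$ controls, for all $n$ at once, the Galois-invariant classes that are not algebraic. Skorobogatov and Zarhin [SZ] proved that this group is finite for abelian varieties and K3 surfaces, and asked whether it is always finite. Our main result says that it is.

**Theorem A.** *(i) For every $d\ge 1$, only finitely many elements of $\mathrm{Br}(\overline X)$ have at most $d$ conjugates under $\Gamma$. In particular, $\mathrm{Br}(\overline X)^\Gamma$ is finite.*

*(ii) There is a constant $c>0$ such that, for almost all primes $p$, every element of order $p$ in $\mathrm{Br}(\overline X)$ has at least $c\log p$ conjugates.*

In terms of cycle classes this gives the following.

**Theorem B.** *(i) The cokernel of $(\mathrm{NS}(\overline X)/n)^\Gamma\hookrightarrow H^2(\overline X,\mu_n)^\Gamma$ has bounded order when $n$ varies. It is zero if $n$ has no small prime factors.*

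*(ii) The map $\mathrm{NS}(\overline X)^\Gamma\otimes\hat{\mathbb Z}\to H^2(\overline X,\hat{\mathbb Z}(1))^\Gamma$ is an isomorphism.*

Part (ii) contains the $\ell$-adic Tate conjecture for divisors, and no case of that conjecture is used in the proof. The $\ell$-adic conjecture, even for all $\ell$, only says that each $\ell$-primary part of $\mathrm{Br}(\overline X)^\Gamma$ is finite. The further content of Theorem A is that almost all of these parts vanish, uniformly over extensions of bounded degree.

The same distinction separates the Mumford–Tate conjecture from Serre's integral refinement of it. Cadoret and Moonen [CM] proved the refinement for K3 surfaces, and for abelian varieties that satisfy the usual conjecture. Orr and Skorobogatov [OS] showed that the refinement implies a uniform bound for the Brauer groups of all forms of a variety. We obtain this bound for every $X$, without hypotheses (Corollary 7.2). We do not prove the Mumford–Tate conjecture itself: our results concern the invariants of the Galois image in $H^2$, and do not determine the image.

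To explain the proof, suppose that $X$ is a simply connected surface over a number field, with a Lefschetz pencil. Let $J$ be the Jacobian of the pencil and $T$ the transcendental lattice. A class $\beta\in T\otimes\mathbb Q/\mathbb Z$ defined over a number field $K'$ gives a $J$-torsor $Y$ over $K'$. If $\beta$ is close to $0$ in the real torus $T_{\mathbb R}/T$, then $Y(\mathbb C)$ is close to $J(\mathbb C)$, and so has an almost holomorphic section. If $\beta$ has large order, $Y$ has no multisection of small degree, and its Seshadri constants are large.

These two facts produce a non-zero Wronskian on $Y$ that is very small near the almost holomorphic section. At the finite places, results on the wild Brauer group bound the Wronskian uniformly in $\beta$. The product formula then gives a lower bound $\exp(-C[K':\mathbb Q])$ for the distance from $\beta$ to $0$ (Theorem 6.2). Dirichlet's box principle finishes the proof.

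Twisting a fibration by Brauer classes in order to study Tate classes goes back to Artin and Swinnerton-Dyer [ASD]; see also [LMS] and [Ch]. Those arguments need a bounded family of twists, and we have none. Our substitute is in the tradition of Masser–Wüstholz [MW] and of Bost's slope method [Bo]. The determinant estimate in Section 3 is of the kind introduced by Bombieri and Pila [BP].

Section 1 reduces Theorem A to simply connected surfaces. In Section 2 we construct the torsors and study them at the finite places. Section 3 bounds their Seshadri constants. Sections 4 and 5 contain the estimates for the Wronskian, and Section 6 proves Theorem A. Section 7 gives the applications.

## 1. Reduction to simply connected surfaces

**1.1** Fix an embedding $\bar k\subset\mathbb C$, and put $\mathfrak t(X)=H^2(X(\mathbb C),\mathbb Z(1))/\mathrm{NS}(\overline X)$. This is a lattice. By (0.1), $\mathfrak t(X)\otimes\mathbb Q/\mathbb Z$ is a subgroup of finite index in $\mathrm{Br}(\overline X)$. Theorem A is therefore equivalent to the same assertion for this subgroup. It is not affected by a finite extension of $k$, nor by blowing up points.

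Write $X\prec X'$ if there is an injection $\mathfrak t(X)_{\mathbb Q}\to\mathfrak t(X')_{\mathbb Q}$ that is Galois-equivariant after tensoring with $\mathbb A_f$. A multiple of it induces an equivariant map $\mathfrak t(X)\otimes\mathbb Q/\mathbb Z\to \mathfrak t(X')\otimes\mathbb Q/\mathbb Z$ with finite kernel. So Theorem A for $X'$ implies Theorem A for $X$.

**1.2 Proposition.** *It suffices to prove Theorem A for simply connected surfaces over number fields.*

*Proof.* Spread $X$ out to a smooth projective family over a variety defined over a number field. Some closed fibre $X_s$ has the same geometric Picard number as $X$ ([An]; [MP], Thm. 1.1). Specialization identifies the groups $\mathfrak t\otimes\mathbb Q/\mathbb Z$ of $X$ and $X_s$, and Galois orbits can only become smaller. So we may assume that $k$ is a number field. (A similar reduction appears in [Qi].)

For curves there is nothing to prove. If $\dim X>2$ and $S\subset X$ is a smooth complete intersection surface, the Lefschetz theorems on hyperplane sections and on $(1,1)$-classes give $X\prec S$.

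Now let $X$ be a surface. After blowing up, we have a fibration $f\colon X\to\mathbb P^1$ with a section, smooth over an affine open $U$. By [De], §4, its Jacobian is isogenous to $P\times_U (E\times U)$, where $E$ is an abelian variety and the monodromy on $H_1(P_t,\mathbb Q)$ has no non-zero coinvariants.

Let $Z$ be a smooth projective compactification of the total space $P$. Then $\pi_1(Z)$ is a quotient of $H_1(P_t,\mathbb Z)\rtimes\pi_1(U)$. The zero section extends to $\mathbb P^1$, so the image of $\pi_1(U)$ is trivial. Hence $\pi_1(Z)$ is a quotient of the coinvariants of $H_1(P_t,\mathbb Z)$, and is finite.

After further blowing up, the Abel–Jacobi map gives a morphism $j\colon X\to Z$. By the Leray spectral sequence, $H^2(X_U,\mathbb Q)$ is spanned by the class of the section, the image of $H^2(P)$, and the image of $H^1(U)\otimes H^1(E)$. The last space is pure of weight $3$. Taking the weight $2$ part gives
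$$H^2(X,\mathbb Q)=\mathrm{NS}(\overline X)_{\mathbb Q}+j^*H^2(Z,\mathbb Q).$$
If $\dim Z=1$, then $\mathfrak t(X)=0$. Otherwise $j_*$ is injective on the orthogonal complement of $\mathrm{NS}(\overline X)$. Composing it with the inverse of the hard Lefschetz isomorphism of $Z$ gives a morphism of Hodge structures into $H^2(Z)$, which shows that $X\prec Z$. Finally $Z\prec\widetilde Z$, where $\widetilde Z$ is the universal cover, and a complete intersection surface in $\widetilde Z$ is simply connected. ∎

## 2. The torsors attached to Brauer classes

**2.1** Until the end of Section 6, $X$ is a simply connected surface over a number field $K\subset\mathbb C$. After blowing up and enlarging $K$, we assume that $K$ is totally imaginary and that there is a Lefschetz fibration $f\colon X\to\mathbb P^1$ with a section and with fibres of genus $g\geq1$. Choose a coordinate $t$ and an open set $U\subset\mathbb A^1$ containing $0$ over which $f$ is smooth. Put $\Sigma=\mathbb P^1\setminus U$.

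Let $J\to U$ be the Jacobian, and let $\omega$ generate $\Omega^g_{J/U}$. Let $\Theta$ be a symmetric line bundle on $J$, rigidified along the zero section, that represents four times the principal polarization. Fix an embedding $J\subset\mathbb P^M\times U$ with $\Theta=\mathcal O(1)$, and let $x_0,\dots,x_M$ be the coordinates.

At each place $v$ the bundle $\Theta$ has the standard metric $\|s\|_{\rm st}=|s|/\max|x_i|$. It also has the canonical metric $\|\cdot\|$, for which $[2]^*\Theta\cong\Theta^4$ is an isometry. The Nullstellensatz and Tate's telescoping argument give (cf. [CS])
$$\bigl|\log(\|\cdot\|/\|\cdot\|_{\rm st})\bigr|\le c_v+c\sum_{s\in\Sigma}\log^+|t-s|_v^{-1},\tag{2.1.1}$$
where $|t-\infty|$ means $|t|^{-1}$, and $c_v=0$ for almost all $v$. In the same way, over the function field $\bar K(t)$ the two metrics agree at the places in $U$ and differ by a bounded amount at the places in $\Sigma$. We write $h$ and $\hat h$ for the corresponding heights.

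**2.2** Let $T\subset H^2(X(\mathbb C),\mathbb Z(1))$ be the orthogonal complement of $\mathrm{NS}(\overline X)$. The map $T\otimes\mathbb Q/\mathbb Z\to\mathrm{Br}(\overline X)$ is surjective with finite kernel. Fix a norm on $T_{\mathbb R}$, and let $\|\beta\|$ be the distance from $\beta$ to $0$ in $T_{\mathbb R}/T$.

Let $\beta\in T\otimes\mathbb Q/\mathbb Z$ be killed by $n$ and fixed by $\mathrm{Gal}(\bar K/K')$. We view it in $H^2(\overline X,\mu_n)$. Since $H^1(\overline X,\mu_n)=0$ and $X(K)\neq\emptyset$, the Hochschild–Serre spectral sequence shows that $\beta$ lifts to a class $\tilde\beta\in H^2(X_{K'},\mu_n)$. Let $\alpha\in\mathrm{Br}(X_{K'})$ be the image of $\tilde\beta$.

The class $\tilde\beta$ has degree $0$ on the fibres, so it defines an element of $H^1(U_{K'},J[n])$. Twisting $[n]\colon J\to J$ by this element gives a $J$-torsor $Y$ over $U_{K'}$ and a finite étale morphism
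$$\pi\colon Y\to J,\qquad \pi(y+a)=\pi(y)+na .$$
We call $Y$ *the torsor of $\tilde\beta$*, and write $Y_0$ for its fibre at $t=0$.

For a field $L\supset K'(t)$, let $X_L$ be the base change of the generic fibre of $f$. Under the isomorphism $\mathrm{Br}(X_L)/\mathrm{Br}(L)\cong H^1(L,J)$, the class $\alpha$ corresponds to $\pm[Y]$. This has two consequences.

- If $\alpha$ vanishes on $X_L$, then $Y(L)\ne\emptyset$.
- By Tsen's theorem, the order of $Y$ in $H^1(\bar K(t),J)$ is the order of the image of $\beta$ in $\mathrm{Br}(\overline X)$.

We call the latter number *the order of $Y$*. It divides $n$, and it tends to infinity when $\beta\neq0$ and $\|\beta\|\to0$.

**2.3** Let $v$ be a finite place of $K$ and let $r\in|\bar K_v^*|$. We say that $Y$ is *split at $(v,r)$* if the following holds for every $K$-embedding $K'\subset\bar K_v$. For some finite extension $F$ of $K_v$ containing $K'$, with $r\in|F^*|$, the torsor $Y$ has a point over the strict henselization of $F(t)$ for the Gauss norm $|\sum a_it^i|=\max|a_i|r^i$.

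**2.4 Proposition.** *(i) There are numbers $r_v\in(0,1]$, equal to $1$ for almost all $v$ and independent of $Y$, such that $Y$ is split at $(v,r)$ whenever $v\nmid n$ and $r<r_v$.*

*(ii) There is a $p_0$, depending only on $X$, with the following property. If $n=p$ is a prime with $p>\max(p_0,[K':\mathbb Q]+1)$, then $Y$ is split at $(v,r)$ for all $v\mid p$ and all $r$.*

*(iii) Given $p$ and $d$, there is an integer $N_{p,d}\geq1$ with the following property. If $n$ is a power of $p$ and $[K':K]\le d$, then the torsor of $N_{p,d}\tilde\beta$ is split at $(v,r)$ for all $v\mid p$ and all $r$.*

*Proof.* (i) For almost all $v$, $J$ extends to an abelian scheme over $\mathcal O_v[[t]]$, and we take $r_v=1$. For the other $v$, choose $l\ge3$ prime to $v$, and choose $r_v$ such that $J[l]$ becomes constant on $|t|<r_v$ over a finite extension of $K_v$.

For $F$ large enough, Raynaud's criterion shows that $J$ has semistable reduction at the Gauss valuation. Wild inertia therefore acts trivially on $J[n]$. It acts on $\pi^{-1}(0)$ by translations of order prime to $v$, hence trivially too. A uniformizer of $F$ is a uniformizer for the Gauss valuation. Adjoining a root of it to $F$ thus splits $\pi^{-1}(0)$ over the strict henselization.

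For (ii) and (iii) we make a preliminary remark. Suppose that, over some $p$-adic field $F$, the class $\alpha$ vanishes at all closed points of $X_F$. By [CP], $X_F$ has a regular proper flat model $\mathcal X$ over $\mathcal O_F$. By Saito and Sato ([SS], Thm. 1.1.3), the classes that vanish at all closed points are those of $\mathrm{Br}(\mathcal X)$.

Let $R$ be the strict henselization of any of the Gauss valuation rings in 2.3, and let $L$ be its fraction field. The curve $X_L$ has a regular proper flat model $\mathcal C$ over $R$ that maps to $\mathcal X$. We have $\mathrm{Br}(\mathcal C)=0$ ([Gr], §3; [CTOP], §1). So $\alpha$ vanishes on $X_L$, and $Y$ has a point over $L$. Since constant classes die in a finite extension, it is enough in each case to show that, over some $F$, the relevant class differs from a constant class by one that vanishes at all closed points.

(ii) Choose $p_0$ such that above every $p>p_0$ the surface $X$ has good reduction $X_v$ with $H^0(X_v,\Omega^1)=0$. Let $F$ be a completion of $K'$ above $p$. Its ramification index $e$ is less than $p-1$.

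We use Kato's filtration $\mathrm{fil}_\bullet$ on $\mathrm{Br}(X_F)$, as in [Ka] and [BN]. It is defined by the vanishing of symbols with $1+\varpi^{j+1}u$, where $\varpi$ is a uniformizer. As $e+1>ep/(p-1)$, the element $1+\varpi^{e+1}u$ is a $p$-th power in the relevant henselian ring. Hence $\alpha\in\mathrm{fil}_e$.

For $j\ge1$ the refined Swan conductor embeds $\mathrm{fil}_j/\mathrm{fil}_{j-1}$ in the group of pairs $(\omega_2,\omega_1)$ consisting of a $2$-form and a $1$-form on the special fibre. These forms are regular and satisfy $d\omega_1=\pm j\,\omega_2$ ([BN], Thm. B and §2). Here $\omega_1=0$, so $\omega_2=0$ for $1\le j\le e$. Thus $\alpha\in\mathrm{fil}_0$.

The residue of $\alpha$ is killed by $p$, so it vanishes over $F(\varpi^{1/p})$. By [BN], Thm. A(1), a class in $\mathrm{fil}_0$ with residue zero vanishes at all closed points.

(iii) For each $v\mid p$, let $F$ be the compositum of the finitely many extensions of $K_v$ of degree at most $d$. The groups $H^2(X_F,\mu_{p^j})$ are finite. So the maximal divisible subgroup of $\mathrm{Br}(X_F)[p^\infty]$ has finite index, and it is the image of $H^2(X_F,\mathbb Z_p(1))\otimes\mathbb Q_p/\mathbb Z_p$. Let $N_{p,d}$ be the product of these indices over all $v\mid p$.

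It remains to show that every $\xi\in H^2(X_F,\mathbb Q_p(1))$ pairs to zero with all zero-cycles of degree $0$. After a finite extension of $F$, it suffices to treat $x-x'$, where $x$ and $x'$ are rational points on a smooth ample curve $C\subset X_F$. Subtracting a multiple of $[C]$, we may assume that $\xi$ has degree $0$ on $C$.

Then $\xi|_C$ defines a class in $H^1(F,H^1(\overline C,\mathbb Q_p(1)))$. Up to sign, it is the image of $\xi$ under the connecting map of
$$0\to H^1(\overline C)\to H^2_c(\overline X\setminus\overline C)\to\mathrm{Ker}\bigl(H^2(\overline X)\to H^2(\overline C)\bigr)\to0 ,$$
with coefficients in $\mathbb Q_p(1)$; see [Ja], §9. The middle term is a de Rham representation [Ki], so the class lies in $H^1_g$. For the Tate module of an abelian variety, $H^1_g$ is the image of the Kummer map ([BK], Example 3.11). This image is isotropic for the Tate pairing. As $\langle\xi,x-x'\rangle$ is the Tate pairing of $\xi|_C$ with the Kummer class of $x-x'$, it is zero. ∎

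**2.5 Definition.** The torsor $Y$ is *admissible* if it is split at $(v,r)$ for all finite places $v$ and all $r<r_v$.

## 3. A lower bound for Seshadri constants

**3.1** Let $\overline J$ be the closure of $J$ in $\mathbb P^M\times\mathbb P^1$, and let $\overline Y$ be the normalization of $\overline J_{K'}$ in $Y$. For a real number $\eta\in(0,1]$ put
$$m=\lceil\eta n^2\rceil,\qquad \mathcal L=\pi^*\mathcal O(1,m).$$
This is an ample line bundle on $\overline Y$. If $Y=J$, the zero section has degree about $\eta n^2$ with respect to $\mathcal L$. The next result says that a torsor of large order behaves differently.

**3.2 Proposition.** *Let $A\ge1$. There are $\eta_0>0$ and $N_0$ such that, if $\eta\le\eta_0$ and the order of $Y$ is at least $N_0$, the Seshadri constant of $\mathcal L$ at every point $x\in Y_0(\bar K)$ is at least $2A\eta n^2$.*

We first prove a lemma over the function field. Let $\Omega$ be an algebraic closure of $\bar K(t)$. Valuations over $t=0$ are normalized by $v(t)=1$.

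**3.3 Lemma.** *There are constants $c,c_g>0$ with the following property. Given distinct points $P_1,\dots,P_N\in J(\Omega)$, there is a non-zero element $\delta\in\bigotimes_jP_j^*\Theta^{N^2}$ such that:*

*(i) $\log\|\delta\|\le cN$ at the places over $\Sigma$, and $\log\|\delta\|\le0$ at all other places;*

*(ii) if at a place over $0$ some $\nu\ge2$ of the points are congruent modulo $t^\lambda$, with $\lambda>0$, then $-\log\|\delta\|\ge c_g\lambda\nu^{1+1/g}$ at that place.*

*Proof.* The theta group of $\Theta^{N^2}\cong[N]^*\Theta$ acts irreducibly on its space of sections [Mu]. Its elements of finite order are isometries for all the canonical metrics. The sections are therefore spanned by translates of one non-zero section $[N]^*x_i$. These translates have norm at most $e^c$ over $\Sigma$, and at most $1$ elsewhere.

As $\Theta$ is very ample, $\Theta^{N^2}$ separates the $N$ points. So we can choose translates $s_1,\dots,s_N$ with $\delta=\det(s_i(P_j))\ne0$. This gives (i).

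For (ii), expand the $s_i$ as integral power series in $g$ local coordinates centred at one of the $\nu$ congruent points. Each $\nu\times\nu$ minor in the corresponding columns is a sum of terms involving $\nu$ distinct monomials. The degrees of $\nu$ distinct monomials add up to at least $c_g\nu^{1+1/g}$. ∎

*Proof of Proposition 3.2.* Put $\kappa=1/(2A)$. Fix $N\geq 8/\kappa$ so large that
$$\frac{\kappa}{2}\cdot\frac{c_g\kappa}{4}\Bigl(\frac{\kappa N}{4}\Bigr)^{1+1/g}\ge c\,|\Sigma|\,N+1 .\tag{3.3.1}$$
Let $C\subset\overline Y_{\bar K}$ be an integral curve with multiplicity $\mu>0$ at $x$. We must show that $\mathcal L\cdot C\ge2A\eta n^2\mu$. If $C\subset Y_0$, this holds as soon as $2A\eta\le1$, because $\mathcal L|_{Y_0}$ is numerically $n^2\Theta$.

Otherwise $C$ has degree $e>0$ over $\mathbb P^1$, and corresponds to conjugate points $y_1,\dots,y_e\in Y(\Omega)$. The order of $Y$ divides $e$, so we may assume $e\ge N$. We have
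$$\mathcal L\cdot C=e\,\bigl(h(\pi y_1)+m\bigr),\qquad h(\pi y_1)\geq 0.$$
If $\mu\le\kappa e$, we are done. Assume that $\mu>\kappa e$.

Fix a valuation $v$ of $\Omega$ over $0$, and local parameters $t,z_1,\dots,z_g$ at $x$. For $y\in Y(\Omega)$ put $\lambda(y)=\min\{1,v(z_1(y)),\dots,v(z_g(y))\}$ if $y$ specializes to $x$, and $\lambda(y)=0$ otherwise. Then $\mu=\sum_{i\le e}\lambda(y_i)$.

As $\sigma$ runs through the Galois group, the mean value of $\sum_{j\le N}\lambda(\sigma y_j)$ is therefore at least $\kappa N$. For a proportion at least $\kappa/2$ of the $\sigma$, this sum is at least $\kappa N/2$. For those $\sigma$, at least $\kappa N/4$ of the terms are at least $\kappa/4$, and the corresponding points $\sigma y_j$ are congruent modulo $t^{\kappa/4}$.

Apply Lemma 3.3 to the points $P_j=y_j-y_1$, for $j\le N$. The product formula and (3.3.1) give $N^2\sum_j\hat h(P_j)\ge1$. On the other hand,
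$$n^2\hat h(P_j)=\hat h(\pi y_j-\pi y_1)\le4\hat h(\pi y_1).$$
Hence $\hat h(\pi y_1)\ge n^2/(4N^3)$. If $N_0$ is large then so is $n$, and we get $h(\pi y_1)\ge n^2/(8N^3)$. Since $\mu\le e$, it suffices to take $\eta_0=1/(16AN^3)$. ∎

## 4. The Wronskian

**4.1** Fix $\eta$, and fix $\gamma>0$. For a large integer $q$ put
$$D=qn^2,\qquad B=\lfloor\gamma D\rfloor,\qquad N=\binom{B+g+1}{g+1}.$$
From now on, $o(1)$ refers to $q\to\infty$ with $Y$ fixed. Constants called $C$ never depend on $Y$, $n$, $K'$ or $q$.

The ring $\bigoplus_qH^0(\overline Y,\mathcal L^q)$ is a finite module over $\bigoplus_qH^0(\mathbb P^M\times\mathbb P^1,\mathcal O(q,mq))$. So $H^0(\overline Y,\mathcal L^q)$ is spanned by a set $\mathcal F_q$ of products of monomials with finitely many fixed generators. View $F\in\mathcal F_q$ as a section of $\pi^*\Theta^q$ on $Y$. At every place $w$ of $K'$ we have
$$\|F\|_{\rm st}\le b_w(Y)\,\max(1,|t|_w)^{mq}.\tag{4.1.1}$$
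Here $b_w(Y)$ is independent of $q$, and equals $1$ for almost all $w$.

Let $F_1,\dots,F_N\in\mathcal F_q$. The determinant of their jets of order $B$ is a section of $\pi^*\Theta^{qN}\otimes K_Y^{\,l}$, where $l=NB/(g+2)$. The form $\omega$ is translation invariant, so it defines a form on $Y$, and $dt\wedge\omega$ trivializes $K_Y$. We obtain the *Wronskian*
$$W\in H^0(Y,\pi^*\Theta^{qN}).$$
To compute it, let $\psi(t,z)$ be an analytic chart centred at $y$, with $\psi^*(dt\wedge\omega)=u\,dt\wedge dz$. Let $\mathbf e$ be a frame of $\psi^*\pi^*\Theta$. Then
$$W(y)=\det\bigl(\text{Taylor coefficients of degree}\le B\text{ of the }F_i/\mathbf e^q\bigr)\cdot u(y)^{-l}\,\mathbf e(y)^{qN}.\tag{4.1.2}$$

**4.2** Over a small complex disc in $U$, write $J=\mathbb C^g/(\mathbb Z^g+\tau(t)\mathbb Z^g)$ and put
$$\varphi(t,z)=4\pi\;{}^{\mathrm t}(\mathrm{Im}\,z)\,(\mathrm{Im}\,\tau(t))^{-1}(\mathrm{Im}\,z).$$
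The pull-back of $\Theta$ to the product of the disc with $\mathbb C^g$ has a holomorphic frame of canonical norm $e^{-\varphi}$. Over the disc we have $(Y,\pi)\cong(J,[n])$. So in the same coordinates $\pi^*\Theta$ has a frame of norm $e^{-n^2\varphi}$.

**4.3 Proposition.** *There are constants $C_v\geq0$, zero for almost all places $v$ of $K$, with the following property. Let $Y$ be admissible, let $w\mid v$ be a place of $K'$, and let $y\in Y_0(\bar K'_w)$. Then*
$$\log\|W(y)\|\le N\bigl(C_vD+\log b_w(Y)\bigr),$$
*with an extra term $N\log N$ on the right if $v$ is archimedean.*

*Proof.* If $v$ is archimedean, represent $y$ by a point in a fixed fundamental domain, and use the frame of 4.2. By (2.1.1) and (4.1.1), we have $|F_i/\mathbf e^q|\le b_w(Y)e^{CD}$ on a polydisc of fixed size around $y$. Now apply Cauchy's inequality and (4.1.2).

Let $v$ be finite. We work over $\mathbb C_v$, with the usual distance on $\mathbb P^M\times\mathbb A^1$. After decreasing finitely many $r_v$, there are constants $\kappa_v\ge1$, equal to $1$ for almost all $v$, such that the following holds over $|t|<r_v$.

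(a) The ratio of the two metrics on $\Theta$ lies between $\kappa_v^{-1}$ and $\kappa_v$.

(b) Addition on $J$ is $\kappa_v$-Lipschitz.

(c) For every point $a$ of a fibre $J_s$ there is a $\kappa_v$-Lipschitz analytic map $\phi_a$, compatible with $t$, from the polydisc $\{|t-s|<r_v,\ |z_i|<r_v\}$ to $J$. It satisfies $\phi_a(s,0)=a$ and $\phi_a^*(dt\wedge\omega)=u\,dt\wedge dz$, with $|u(s,0)|\ge\kappa_v^{-1}$.

At almost all places these facts follow from the smooth projective model. At the others they follow from the Nullstellensatz and the implicit function theorem, applied to the fixed variety $J$ over a closed disc in $U$.

Call an analytic map to $J$ *small* if its image in $\mathbb P^M$ lies in one residue class. For such a map, one of the coordinates $x_i$ is a frame of $\Theta$ with $|\log\|x_i\||\le\log\kappa_v$.

Fix $r\in|\bar K_v^*|$ with $r<r_v/\kappa_v$. We first bound $W$ over generic points of the closed disc $|t|\le r$.

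Since $Y$ is split at $(v,r)$, it has a section over an étale neighbourhood of the generic point of the reduction of this disc. After shrinking the neighbourhood, the composite of the section with $\pi$ extends to the integral model of $\mathbb P^M$. Hence, on all but finitely many of the open discs of radius $r$ inside $|t|\le r$, there is an analytic section $y_0$ of $Y$ such that $Q=\pi\circ y_0$ is small.

Let $y'\in Y_s$, with $s$ in one of these open discs. Put $a=y'-y_0(s)$. Consider the chart $\psi=y_0+\phi_a$ on the open polydisc of radius $r/\kappa_v^2$ centred at $(s,0)$. By (b), (c) and the Schwarz lemma for $Q$, the three maps $\phi_a$, $Q$ and $\phi_a+Q$ are small on this polydisc.

We have $\pi\psi=n\phi_a+Q$. The theorem of the cube gives an isometry
$$(n\phi_a+Q)^*\Theta\cong(\phi_a+Q)^*\Theta^{n}\otimes\phi_a^*\Theta^{n^2-n}\otimes Q^*\Theta^{1-n}.$$
So $\psi^*\pi^*\Theta$ has a frame $\mathbf e$ with $|\log\|\mathbf e\||\le2n^2\log\kappa_v$. It follows that $|F_i/\mathbf e^q|\le b_w(Y)\kappa_v^{3D}$ on the polydisc. By Cauchy's inequality and (4.1.2),
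$$\|W(y')\|\le\bigl(b_w(Y)\,\kappa_v^{5D+3B}\,r^{-B}\bigr)^N.\tag{4.3.1}$$

Now return to $y\in Y_0$. The section $t\mapsto\phi_{\pi y}(t,0)$ of $J$ is small on the closed disc $|t|\le r$. Its inverse image under $\pi$ is a finite étale cover of this disc and contains $y$. For a suitable $i$, the quotient $W/x_i^{qN}$ is an analytic function on the cover.

The maximum of this function is attained over all but finitely many residue classes of the disc, as one sees from its characteristic polynomial. So (4.3.1) also holds at $y$, up to a factor $\kappa_v^{2qN}$. Letting $r$ tend to $r_v/\kappa_v$ gives the result, with $C_v=(7+4\gamma)\log\kappa_v-\gamma\log r_v$. ∎

## 5. The estimate near the almost holomorphic section

**5.1** We now work at the place $\iota$ given by the inclusion $K'\subset\mathbb C$. Assume that $\varepsilon=\|\beta\|$ is positive and small.

Cover $\mathbb P^1(\mathbb C)$ by finitely many small discs $\Delta_i$, with coordinates $t_i$. We arrange that $\Delta_0\subset U$ is centred at $0$, with $t_0=t$, and that each point of $\Sigma$ is the centre of one disc and lies outside the closures of all the others. Choose smaller concentric discs $\Delta_i'$ that still cover, and choose $s_0>0$ with $\{|t|\le2s_0\}\subset\Delta_0$.

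On a neighbourhood of each $\overline\Delta_i$, minus $\Sigma$, choose coordinates $z\in\mathbb C^g$ as in 4.2. Near a point of $\Sigma$ we use a symplectic basis whose first half is invariant under the Picard–Lefschetz transformation. Then $\mathrm{Im}\,\tau$ is single-valued and bounded below. So the functions $\varphi_i$ of 4.2 satisfy $0\le\varphi_i\le C|z|^2$, where $|z|=\max|z_j|$.

The classes in $T$ are orthogonal to all components of all fibres. They therefore define classes in $H^1(\mathbb P^1,R^1f_*\mathbb Z(1))$. This sheaf has no $H^1$ on the discs $\Delta_i$, so we can fix Čech cocycles for a basis of $T$.

Write $\beta$ in this basis, with rational coefficients of size $O(\varepsilon)$. We find that $(Y,\pi)$ is obtained from copies of $(J,[n])$ over the $\Delta_i\setminus\Sigma$ by gluing along torsion sections of size $O(\varepsilon)$. More precisely, the point with coordinate $z$ in chart $j$ has coordinate
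$$G_{ij}(t)\,z+\beta_{ij}(t),\qquad |G_{ij}|\le C,\quad|\beta_{ij}|\le C\varepsilon,\tag{5.1.1}$$
in chart $i$. The matrices $G_{ij}$ do not depend on $Y$. In particular, chart $0$ identifies $Y_0(\mathbb C)$ with $J_0(\mathbb C)$.

Let $F$ be a linear combination of $F_1,\dots,F_N$ with coefficients of absolute value at most $1$. On chart $i$ put
$$u_i=D^{-1}\log\|F\|+\varphi_i+2\eta\log|t_i|,$$
where the last term is omitted unless the centre of $\Delta_i$ lies in $\Sigma$. By 4.2 this function is plurisubharmonic away from $\Sigma$.

If $n$ is large in terms of $\eta$, as we assume, then (2.1.1) and (4.1.1) give $u_i\le C+o(1)$ for $|z|\le1$. So $u_i$ extends to a plurisubharmonic function across the centre. For $0<r\le1$ put
$$\mu(r)=\max_i\ \sup\{u_i(t,z):t\in\Delta_i,\ |z|\le r\}.$$

**5.2 Lemma.** *There are constants $a\ge1$ and $\nu>0$, independent of $\eta$, with the following property. Suppose that $F$ vanishes to order at least $a\eta D$ at the point $(0,z_0)$ of chart $0$, and that $\rho=\max(|z_0|,\varepsilon)\le1/2$. Then*
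$$\mu(2\rho)\le\nu\eta\log\rho+C+o(1),$$
*where $C$ may depend on $\eta$.*

*Proof.* By (5.1.1) there is a constant $C_1$, independent of $\eta$, such that the following holds for $C_1\varepsilon\le r\le1$. A point over $\Delta_i\cap\Delta_j$ with $|z|\le r/C_1$ in chart $j$ has $|z|\le r$ in chart $i$, and there
$$|u_i-u_j|\le C_1(\eta+r^2).\tag{5.2.1}$$

We claim that there are constants $\theta>0$ and $C_2\ge1$, independent of $\eta$, with the following property. If $C_2\varepsilon\le r\le1/5$, if $\delta\geq0$, and if $u_0\le\mu(5r)-\delta$ on $\{|t|\le s_0,\ |z|\le r\}$, then
$$\mu(r/C_2)\le\mu(5r)-\theta\delta+C_2(\eta+r^2).\tag{5.2.2}$$

Indeed, suppose that $u_i\le\mu(5r)-\delta'$ for $t$ in a fixed small disc inside $\Delta_i$ and $|z|\le r'$, where $r'\le r$. Apply the two-constants theorem in the variable $t$, for each fixed $z$. It gives $u_i\le\mu(5r)-\theta_0\max(\delta',0)$ on $\Delta_i'\times\{|z|\le r'\}$, with $\theta_0>0$ depending only on the discs. By (5.2.1), this estimate passes to a fixed small disc in any $\Delta_j'$ that meets $\Delta_i'$. In doing so we divide $r'$ by $C_1$ and lose $C_1(\eta+r^2)$.

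Starting from chart $0$, we reach every $\Delta_i'$ in a bounded number of steps. One more application of (5.2.1) passes from the $\Delta_i'$ to the $\Delta_i$. This proves the claim.

On chart $0$ we have $u_0=D^{-1}\log|F/\mathbf e^q|$, with $\mathbf e$ the frame of 4.2. Suppose $|z_0|\le r$. Apply the Schwarz lemma on the polydisc with centre $(0,z_0)$ and radii $2s_0$ and $4r$. It shows that the hypothesis of the claim holds with $\delta=a\eta\log2$.

Choose $a$ with $\theta a\log2\ge2C_2+1$. Then (5.2.2) gives
$$\mu(r/C_2)\le\mu(5r)-\eta\qquad\text{for }\max(|z_0|,C_2\varepsilon)\le r\le\sqrt\eta/5 .$$
Iterate this inequality, starting from $\mu(\sqrt\eta)\le C+o(1)$. The lemma follows, with $\nu=1/\log(5C_2)$. ∎

**5.3** We now fix all the parameters. Choose $A\ge\max(1,\nu)$ such that
$$\frac A2\Bigl(\frac\nu2\Bigr)^g\frac1{g!}\ \ge\ \frac{2a^{g+1}}{(g+1)!}.\tag{5.3.1}$$
Then choose $\eta\le\eta_0$ as in Proposition 3.2 for this $A$, and put $\gamma=A\eta$.

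Fix a smooth function $\chi\colon J_0(\mathbb C)\to[0,1/2]$ that equals $\sum|z_j|^2$ near the origin and is positive elsewhere. For $\varepsilon^2\le 1/2$ put
$$\Psi_\varepsilon=\tfrac12\log(\chi+\varepsilon^2)\le0 .$$

**5.4 Proposition.** *There is a constant $c_1>0$, independent of $Y$, such that for all $y\in Y_0(\mathbb C)$*
$$\log\|W(y)\|\le ND\bigl(c_1\Psi_\varepsilon(y)+C+o(1)\bigr).$$

*Proof.* Represent $y$ by $(0,z_0)$ with $|z_0|$ minimal, and put $\rho=\max(|z_0|,\varepsilon)$. Then $\Psi_\varepsilon(y)=\log\rho+O(1)$. By the archimedean case of Proposition 4.3, we may assume $\rho\le1/2$.

For $F$ as in 5.1, let $\lambda_{i,j}(F)$ be the coefficient of $t^i(z-z_0)^j$ in $F/\mathbf e^q$. Here $j$ is a multi-index, of total degree $|j|$. For $i+|j|\le B$, Cauchy's inequality gives $|\lambda_{i,j}(F)|\le e^{(C+o(1))D}$.

Let $V\subset\mathbb C^N$ be the space of coefficient vectors for which $F$ vanishes to order at least $a\eta D$ at $y$. Its codimension is at most $(1+o(1))(a\eta D)^{g+1}/(g+1)!$.

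Let $\mathcal B$ be the set of pairs $(i,j)$ with $i\le\gamma D/2$ and $|j|\le\nu\eta D/2$. These pairs satisfy $i+|j|\le B$. For a unit vector in $V$ and $(i,j)\in\mathcal B$, Lemma 5.2 and Cauchy's inequality with radii $s_0$ and $\rho$ give
$$|\lambda_{i,j}(F)|\le e^{D\mu(2\rho)}s_0^{-i}\rho^{-|j|}\le e^{(C+o(1))D}\rho^{\nu\eta D/2}.$$
By (5.3.1),
$$\#\mathcal B-\operatorname{codim}V\ \ge\ (1-o(1))\frac{(a\eta D)^{g+1}}{(g+1)!}=(1-o(1))(a/A)^{g+1}N .$$

Compute the determinant (4.1.2) in an orthonormal basis of $\mathbb C^N$ that contains a basis of $V$. This does not change its absolute value. Each of the $N!$ terms has at least $\#\mathcal B-\operatorname{codim}V$ factors that lie in a row from $\mathcal B$ and a column from $V$. Since $\log N!=o(ND)$, the proposition follows, with $c_1=\frac12\nu\eta\,(a/A)^{g+1}$. ∎

## 6. Proof of Theorem A

We shall apply the product formula at an algebraic point of $Y_0$ that has many conjugates near the origin. For $x\in Y_0(\bar K)$, let $O(x)\subset Y_0(\mathbb C)$ be its orbit under $\mathrm{Gal}(\bar K/K')$, and put
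$$S(x)=\frac{2}{[K':\mathbb Q]}\cdot\frac1{\#O(x)}\sum_{y\in O(x)}\Psi_\varepsilon(y)\ \le0 .$$
In this section $\hat h$ is the absolute Néron–Tate height of $\Theta$ on $J_0(\bar K)$.

**6.1 Lemma.** *There are constants $\lambda\in(0,c_1]$ and $c_2>0$ such that, for every $Y$ with $\varepsilon$ small enough, some $x\in Y_0(\bar K)$ satisfies*
$$n^{-2}\hat h(\pi x)+\lambda S(x)\le1-c_2\,\frac{|\log\varepsilon|}{[K':\mathbb Q]} .$$

*Proof.* The canonical metrics make $\pi^*\Theta|_{Y_0}$ an ample semipositive adelic line bundle. Its arithmetic self-intersection is zero, because this is so on $J_0$. Its curvature at $\iota$ is $n^2\omega_0$, where $\omega_0$ is a fixed translation-invariant Kähler form on $J_0(\mathbb C)$.

The function $\Psi_\varepsilon$ is plurisubharmonic on a fixed neighbourhood of the origin, and is bounded in the $C^2$-norm outside any smaller one, uniformly in $\varepsilon$. So we can fix $\lambda\le c_1$ such that $\omega_\lambda=\omega_0+\lambda\,dd^c\Psi_\varepsilon$ is positive for all $\varepsilon$.

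Multiply the metric at $\iota$ by $\exp(-n^2\lambda\Psi_\varepsilon)$. The resulting adelic line bundle is semipositive, and its height function is $\hat h(\pi x)+n^2\lambda S(x)$. By Zhang's theorem ([Zh], Thm. 1.10), the infimum of this function is at most the normalized height of $Y_0$. That height equals
$$\frac{2n^2\lambda}{(g+1)\,[K':\mathbb Q]\int\omega_0^g}\ \sum_{j=0}^g\int\Psi_\varepsilon\,\omega_\lambda^j\wedge\omega_0^{g-j}.$$

All the integrals in the sum are non-positive. On the ball $|z|\le\varepsilon$ we have $\Psi_\varepsilon\le\log\varepsilon+O(1)$ and $\omega_\lambda^g\ge\lambda^g(dd^c\Psi_\varepsilon)^g$. By scaling, the mass of $(dd^c\Psi_\varepsilon)^g$ on this ball is a positive constant independent of $\varepsilon$. So the term with $j=g$ is at most a positive constant times $\log\varepsilon$. ∎

**6.2 Theorem.** *There are constants $C$ and $N_1$, depending only on $X$ and the choices made above, with the following property. If the torsor $Y$ of $\tilde\beta\in H^2(X_{K'},\mu_n)$ is admissible and has order at least $N_1$, then*
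$$\|\beta\|\ge\exp\bigl(-C\,[K':\mathbb Q]\bigr).$$

*Proof.* Take $N_1\ge\max(N_0,2)$ so large that every $n\ge N_1$ meets the requirement of 5.1. We may assume that $\varepsilon=\|\beta\|$ is small. Choose $x$ as in Lemma 6.1.

By Proposition 3.2, the Seshadri constant of $\mathcal L$ at $x$ is at least $2\gamma n^2$. So for all large $q$ the bundle $\mathcal L^q$ separates jets of order $B=\lfloor\gamma qn^2\rfloor$ at $x$ ([La], Thm. 5.1.17). We can therefore choose $F_1,\dots,F_N\in\mathcal F_q$ with $W(x)\ne0$.

By the product formula, the normalized sum of $\log\|W(x)\|$ over all places of $K'(x)$ is $-qN\hat h(\pi x)$. Estimate the places above $\iota$ by Proposition 5.4, and all the others by Proposition 4.3. Divide by $ND$ and let $q$ tend to infinity. The terms $\log b_w(Y)$ and $\log N$ disappear, and we obtain
$$0\le n^{-2}\hat h(\pi x)+c_1S(x)+C.$$
The constant $C$ is independent of $Y$ and $K'$, because $C_v$ depends only on the place of $K$ below $w$.

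As $S(x)\le0$ and $\lambda\le c_1$, we may replace $c_1$ by $\lambda$. Lemma 6.1 now gives $c_2|\log\varepsilon|\le(C+1)[K':\mathbb Q]$. ∎

**6.3** *Proof of Theorem A.* By Proposition 1.2 and 2.2, it suffices to prove both assertions for the Galois module $T\otimes\mathbb Q/\mathbb Z$. We may assume that $T$ has rank $b>0$. By the box principle, every subgroup of $T_{\mathbb R}/T$ of finite order $n>1$ contains an element $\beta\ne0$ with
$$\|\beta\|\le Cn^{-1/b}.\tag{6.3.1}$$

Let $\beta_0$ have large prime order $p$ and $d$ conjugates. Let $K'$ be its field of definition, so that $[K':K]=d$. If $p\le[K':\mathbb Q]+1$, then (ii) is clear. Otherwise choose a non-zero multiple $\beta$ of $\beta_0$ that satisfies (6.3.1), and lift it as in 2.2. Its torsor has order $p$, and is admissible by Proposition 2.4(i) and (ii). Theorem 6.2 gives $\log p\le Cd$. This proves (ii).

For (i), fix $d$. The set of elements with at most $d$ conjugates is stable under multiplication by integers, and it suffices to bound the orders of its elements. By (ii), only finitely many primes divide these orders. Suppose that for some $p$ the set contains elements $\beta_0$ of arbitrarily large order $p^j$.

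By (6.3.1), the groups generated by the $N_{p,d}\,\beta_0$ contain non-zero elements $\beta$ with $\|\beta\|\to0$. Lift each such $\beta$ to the corresponding multiple of $N_{p,d}\,\tilde\beta_0$. By Proposition 2.4(i) and (iii), the torsors so obtained are admissible. They are defined over fields of bounded degree, and by 2.2 their orders tend to infinity. This contradicts Theorem 6.2. ∎

## 7. Applications

We return to an arbitrary $X$ over a finitely generated field $k$ of characteristic $0$.

**7.1** *Proof of Theorem B.* By (0.1), the cokernel in (i) embeds in $\mathrm{Br}(\overline X)^\Gamma[n]$. So (i) follows from Theorem A.

Passing to the limit in (0.1), the quotient of $H^2(\overline X,\hat{\mathbb Z}(1))$ by $\mathrm{NS}(\overline X)\otimes\hat{\mathbb Z}$ is the Tate module of $\mathrm{Br}(\overline X)$. Its $\Gamma$-invariants form the Tate module of the finite group $\mathrm{Br}(\overline X)^\Gamma$, which is zero. Finally $(\mathrm{NS}(\overline X)\otimes\hat{\mathbb Z})^\Gamma=\mathrm{NS}(\overline X)^\Gamma\otimes\hat{\mathbb Z}$, because $\Gamma$ acts on $\mathrm{NS}(\overline X)$ through a finite group and $\hat{\mathbb Z}$ is flat. ∎

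The next statement is deduced in [OS] from the integral Mumford–Tate conjecture.

**7.2 Corollary.** *For every $d$ there is a constant $C$ such that $\#\mathrm{Br}(\overline{X'})^{\mathrm{Gal}(\bar k/k')}\le C$ for every extension $k'/k$ of degree at most $d$ and every $k'$-variety $X'$ with $\overline{X'}\cong\overline X$.*

*Proof.* The two Galois actions on $H^2(\overline X,\hat{\mathbb Z}(1))$ modulo torsion differ by a cocycle $a_\sigma$ with values in $\mathrm{Aut}(\overline X)$. After an extension of $k'$ of bounded degree, both actions are trivial modulo $3$. By Minkowski's lemma, both are then trivial on $\mathrm{NS}(\overline X)$ modulo torsion.

So $a_\sigma$ fixes an ample class, and hence has finite order on $H^2$ modulo torsion. Being trivial modulo $3$, it acts trivially there. The two actions on $\mathfrak t(X)\otimes\mathbb Q/\mathbb Z$ therefore agree on a subgroup of bounded index. Now apply Theorem A(i). ∎

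**7.3 Corollary.** *(i) The image of $\mathrm{Br}(X)\to\mathrm{Br}(\overline X)$ is finite. If $\mathrm{Pic}(\overline X)$ is torsion-free, the cokernel of $\mathrm{Br}(k)\to\mathrm{Br}(X)$ is finite.*

*(ii) Suppose that $k$ is a number field and that $\mathrm{Pic}(\overline X)$ is torsion-free. Then the Brauer–Manin set of $X$ is open and closed in $X(\mathbb A_k)$. Moreover, $\mathrm{Br}(\mathcal X)$ is finite for every regular proper flat model $\mathcal X$ of $X$ over $\mathcal O_k$, as conjectured by Artin.*

*Proof.* The first assertion is immediate from Theorem A. If $\mathrm{Pic}(\overline X)$ is torsion-free, it is a lattice, so $H^1(k,\mathrm{Pic}(\overline X))$ is finite. The Hochschild–Serre spectral sequence then gives the second assertion. It follows that the Brauer–Manin set is cut out by finitely many locally constant functions.

Since $\mathrm{Br}(\mathcal X)\subset\mathrm{Br}(X)$, it remains to show that only finitely many classes in $\mathrm{Br}(k)$ extend to $\mathcal X$. Such a class has invariant zero at every finite place $v$ with $X(k_v)\ne\emptyset$, and this includes almost all $v$. If $P$ is a closed point of $X$, the class becomes unramified over $k(P)$, so it is killed by $2[k(P):k]$. There are only finitely many classes with these two properties. ∎
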